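\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\mf}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\wti}{\widetilde}
\newcommand{\spt}{\mathrm{spt}\,}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\Index}{index}
\DeclareMathOperator{\aug}{aug}

\title[The Weyl law with a remainder]{The Weyl law for the volume spectrum with a remainder, and effective density of free boundary minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
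\begin{abstract}
For any compact Riemannian manifold $M^{n+1}$, with or without boundary, we prove that the $p$-widths satisfy the Weyl law
$\omega_p=\alpha(n)\vol(M)^{\frac n{n+1}}p^{\frac1{n+1}}$ with an error $O(p^{\frac1{3(n+1)}})$. The error is $O(\log p)$ for smooth Euclidean domains and $O(1)$ for closed flat manifolds. These estimates follow from a formula, valid for every metric up to a bounded error, which expresses the volume spectrum as the Legendre transform of an invariant that is additive under cutting, up to the area of the cut. As an application, when $3\leq (n+1)\leq 7$, we show that a conformal perturbation of size $\epsilon$ near any given point creates a free boundary minimal hypersurface passing near that point, with area $O(\epsilon^{-1})$ and Morse index $O(\epsilon^{-(n+1)})$.
\end{abstract}

\maketitle

\section{Introduction}
\label{S:Intro}

Gromov \cite{Gro88,Gro03} proposed to regard the min-max values
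$\omega_1\leq\omega_2\leq\cdots$ of the area functional on a compact Riemannian manifold $(M^{n+1},g)$ as a nonlinear spectrum. He and Guth \cite{Guth09} showed that $\omega_p$ has the order of $p^{\frac1{n+1}}$. Liokumovich, Marques and Neves \cite{LMN} then proved the Weyl law that he had conjectured: there is a constant $\alpha(n)>0$ such that
\begin{equation}
\label{E:weyl}
\lim_{p\to\infty}\omega_p(M,g)\,p^{-\frac1{n+1}}=\alpha(n)\vol(M,g)^{\frac n{n+1}}.
\end{equation}

\begin{question}
\label{Q:rate}
How fast is the convergence in \eqref{E:weyl}?
\end{question}

Much of what is known about the distribution of minimal hypersurfaces rests on \eqref{E:weyl}. Irie, Marques and Neves \cite{IMN} used it to prove that closed minimal hypersurfaces are dense for generic metrics, and Marques, Neves and Song \cite{MNS} obtained equidistribution. Guang, Li, Wang and Zhou \cite{GLWZ} proved Morse index bounds for the free boundary min-max theory of \cite{LZ}, and deduced generic density in manifolds with boundary; see also \cite{Wang}. Since \eqref{E:weyl} comes without a rate, these arguments do not say how large the area or the index of a hypersurface must be before it visits a given ball.

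For the eigenvalues $\lambda_p$ of the Laplacian, the analogue of Question \ref{Q:rate} is classical. The error in the Weyl law for $\sqrt{\lambda_p}$ is $O(\log p)$ in smooth Euclidean domains by Courant \cite{Cou}, and $O(1)$ in closed manifolds by H\"ormander \cite{Hor}. For the volume spectrum, Chodosh and Mantoulidis \cite{CM} computed $\omega_p=2\pi\lfloor\sqrt p\rfloor$ on the round two-sphere, where the error is therefore bounded but does not tend to zero. The law \eqref{E:weyl} has been carried over to phase transitions \cite{GG}, to one-cycles in three-manifolds \cite{GL}, and to anisotropic energies \cite{DRH}. To our knowledge, however, no rate of convergence was known on any manifold of dimension at least three.

The obstacle is that Courant's argument compares a domain with its pieces from both sides, while only one of the two comparisons has been available for widths. This is the Lusternik--Schnirelmann inequality \cite{Gro03,Guth09,LMN}, which bounds the widths of a domain from below by those of its pieces. It gives the existence of the limit by superadditivity, but it cannot prevent the limit from being approached arbitrarily slowly.

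In this paper we supply a two-sided comparison and answer Question \ref{Q:rate} with a power saving.

\begin{theorem}[Weyl law with a remainder]
\label{T:main}
Let $(M^{n+1},g)$, $n\geq1$, be a compact connected Riemannian manifold with smooth, possibly empty, boundary. Set
\[R_p:=\omega_p(M,g)-\alpha(n)\vol(M,g)^{\frac n{n+1}}p^{\frac1{n+1}}.\]
There is a constant $C=C(M,g)$ such that for all $p\geq1$:
\begin{enumerate}[label=(\roman*)]
\item $|R_p|\leq Cp^{\frac1{3(n+1)}}$;
\item if $g$ is flat, then $|R_p|\leq C\log(p+1)$;
\item if $g$ is flat and $\partial M=\emptyset$, then $|R_p|\leq C$.
\end{enumerate}
\end{theorem}

Parts (ii) and (iii) give the same orders as the theorems of Courant and H\"ormander. We do not know whether $R_p$ is bounded for every metric, and we do not claim that the exponent in (i) is sharp. That exponent arises in a single step, where a curved cell is compared with a flat one. The two results that follow do not use this step, and they hold for all metrics.

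\subsection*{A local formula for the volume spectrum}

For $\mu>0$ we define a min-max invariant $\mf A_\mu(M)$, the \emph{penalized width}. It is obtained from sweepouts with infinitely many parameters, by subtracting $\mu$ from the area for each parameter used. We prove that it is additive when $M$ is cut into pieces, up to the area of the cut, and that
\begin{equation}
\label{E:legendre-intro}
\omega_p(M,g)=\inf_{\mu>0}\big(\mf A_\mu(M)+\mu p\big)+O(1).
\end{equation}
The precise statements are Theorems \ref{T:local} and \ref{T:legendre}. They have the following consequence.

\begin{corollary}
\label{C:concave}
For every $(M,g)$ as in Theorem \ref{T:main}, the sequence $\omega_p(M,g)$ stays within a bounded distance of a concave function of $p$. If $M'$ is a connected $k$-sheeted Riemannian cover of $M$, then $\omega_{kp}(M')-k\,\omega_p(M)$ is bounded independently of $p$.
\end{corollary}

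\subsection*{Effective density of free boundary minimal hypersurfaces}

The density theorems of \cite{IMN,GLWZ} come from a closing lemma: a small perturbation of the metric in a ball creates a minimal hypersurface through that ball. We make this lemma effective. As in \cite{GLWZ}, FBMH stands for a smooth, compact, almost properly embedded free boundary minimal hypersurface. Its boundary may be empty, and its Morse index is computed with variations supported away from the set where its interior touches $\partial M$.

\begin{theorem}[Effective closing lemma]
\label{T:closing}
Let $(M^{n+1},g)$ be as in Theorem \ref{T:main}, with $3\leq(n+1)\leq7$. There is a constant $C=C(M,g)$ with the following property. Let $\epsilon,\delta\in(0,1]$, and let $\phi:M\to[0,1]$ be a smooth function equal to $1$ on some ball $B_\delta(x)\subset M$. Then for some $t\in[0,\epsilon]$, the metric $(1+t\phi)g$ admits a connected FBMH $\Sigma$ which intersects $\spt\phi$ and satisfies
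\[\area(\Sigma)\leq\frac{C}{\epsilon\delta^{n+1}},\qquad
\Index(\Sigma)\leq\Big(\frac{C}{\epsilon\delta^{n+1}}\Big)^{n+1}.\]
\end{theorem}

No genericity is assumed for $g$. The statement is modeled on the quantitative closing lemmas for Reeb flows of Hutchings \cite{Hut22}.

\subsection*{Main ideas of the proof}

Suppose that $M$ is cut into two pieces. To build a $p$-sweepout of $M$ one needs a $k$-sweepout of the first piece and a $(p-k)$-sweepout of the second for \emph{every} $k$, and sweepouts with consecutive values of $k$ must fit together. Optimal sweepouts have no reason to do so. We deal with this in three steps.

First, we minimize over sequences that fit together by definition. Such a sequence is a cycle in a chain complex filtered by ``area minus $\mu$ times dimension'', and $\mf A_\mu$ is the lowest level of an essential cycle. Since there is only one filtration and the coefficients form a field, a K\"unneth formula holds, and $\mf A_\mu$ is exactly additive on products. The idea of merging two filtrations along a line of slope $\mu$ is taken from the Upsilon invariant of Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS}. The sequences themselves are those that define Yang's index \cite{Yang}.

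Second, we estimate the \emph{depth} $\mf D_\mu$ of this complex, that is, the amount by which the level must be raised in order to fill an inessential cycle. This is Usher's boundary depth \cite{Ush}; the linear algebra we use for it is of the kind developed in \cite{Ush,UZ}. The depth of a product is at most the maximum of the depths of the factors, rather than their sum. Hence, when a cube is subdivided dyadically, we pay for the walls of only one cube in each generation. The resulting series converges, and the depth is bounded independently of $\mu$. This is the key estimate of the paper.

Third, we return to the widths. A $p$-sweepout is a truncated sequence, and its failure to be a cycle is a boundary. By the depth estimate, this boundary can be filled efficiently for every $\mu$. The filling has a parity, which is odd for small $\mu$ and even for large $\mu$. Where the parity changes, two fillings add up to an essential cycle, and this proves \eqref{E:legendre-intro}. Theorem \ref{T:main} then follows by comparing $M$ with Euclidean boxes, as in \cite{Cou,LMN}.

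The paper is organized as follows. Section \ref{S:main} contains the definitions and the precise form of \eqref{E:legendre-intro}. In Section \ref{S:equiv} we express the widths in terms of chains. Section \ref{S:product} proves the Product Theorem. Section \ref{S:depth} proves the depth estimate and Theorems \ref{T:local} and \ref{T:legendre}. Theorem \ref{T:main} is proved in Section \ref{S:weyl}, and Theorem \ref{T:closing} in Section \ref{S:density}. The appendix constructs a contraction that is continuous in the mass topology.

\section{Definitions and main results}
\label{S:main}

Throughout, $M$ is as in Theorem \ref{T:main}, and is regarded as a domain in a closed Riemannian manifold of the same dimension. All chains and cohomology groups have coefficients in $\mb Z_2$.

\subsection{The volume spectrum}

Let $\mc Z_n(M,\partial M;\mb Z_2)$ be the space of relative $n$-cycles modulo two that are relative boundaries, with the flat topology, and let $\bar\lambda$ generate its first cohomology group. A continuous map $\Phi$ from a finite complex $Y$ into this space is a \emph{$p$-sweepout} if $\Phi^*(\bar\lambda)^p\neq0$. The \emph{$p$-width} $\omega_p(M,g)$ is the infimum of $\sup_Y\mf M(\Phi)$ over all $p$-sweepouts with no concentration of mass; see \cite{LMN} or \cite[\S7.1]{GLWZ}. Allowing cycles in the other relative homology classes changes $\omega_p$ by a bounded amount, since one can add a fixed cycle, and so does not affect our estimates.

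\subsection{Regions}

A \emph{cell} is the image of $[0,1]^{n+1}$ under a smooth embedding into an $(n+1)$-dimensional Riemannian manifold. A \emph{region} is a finite union of cells with disjoint interiors. The part of a simplex where a given barycentric coordinate is the largest is a projective image of a cube. Hence $M$ is a region, and so is every compact convex polytope with non-empty interior in $\mb R^{n+1}$.

For a region $X$, let $\mc C(X)$ be the space of subsets of $X$, modulo null sets, that have finite perimeter in the interior of $X$. We write $P(E)$ for this relative perimeter, and give $\mc C(X)$ the metric
\begin{equation}
\label{E:metric}
\vol(E\triangle E')+P(E\triangle E').
\end{equation}
The function $P$ is continuous. It is invariant under the involution $T(E)=X\setminus E$, which is a free isometry. We refer to \cite{AFP} for the basic facts on perimeters and traces.

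\subsection{The penalized width}

A \emph{weighted complex} is a chain complex $S=(S_k)_{k\geq0}$ of $\mb Z_2$-vector spaces with a chosen basis, a chain involution $T$ permuting the basis, and a $T$-invariant weight $P\geq0$ on basis elements. For a chain $x$, we let $P(x)$ be the largest weight of a basis element occurring in $x$, with $P(0)=-\infty$. For $x\in S_0$, we let $\aug(x)\in\mb Z_2$ be the parity of the number of basis elements in $x$. We require that $P(\partial x)\leq P(x)$ and $\aug\circ\,\partial=0$.

A \emph{weighted space} is a metric space with a continuous involution $T$ and a continuous invariant function $P\geq0$. Its singular chains form a weighted complex, in which a simplex $\sigma$ has weight $\max P\circ\sigma$.

Given $\mu>0$, let $K_\mu(S)$ be the space of sequences $z=(z_k)_{k\geq0}$ with $z_k\in S_k$ and $P(z_k)-\mu k\to-\infty$. Set
\begin{gather*}
\mf L_\mu(z):=\sup_k\big(P(z_k)-\mu k\big),\qquad \aug(z):=\aug(z_0),\\
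(dz)_k:=\partial z_{k+1}+(1+T)z_k.
\end{gather*}
Since $(1+T)^2=0$, we have $d^2=0$. Moreover $\aug(dz)=0$, and
\[\mf L_\mu(z+z')\leq\max\{\mf L_\mu(z),\mf L_\mu(z')\},\qquad \mf L_\mu(dz)\leq\mf L_\mu(z)+\mu.\]
We call $z\in K_\mu(S)$ a \emph{cycle} if $dz=0$. We call it \emph{odd} or \emph{even} according as $\aug(z)=1$ or $0$. Odd elements have $z_0\neq0$, so they satisfy $\mf L_\mu(z)\geq0$.

\begin{definition}
The \emph{penalized width} of $S$ is
\[\mf A_\mu(S):=\inf\{\mf L_\mu(z): z\in K_\mu(S)\text{ is an odd cycle}\}\in[0,\infty].\]
The \emph{depth} $\mf D_\mu(S)\in[0,\infty]$ is the infimum of all $D\geq0$ such that every even cycle $b\in K_\mu(S)$ can be written as $b=dy$ with $y\in K_\mu(S)$ and $\mf L_\mu(y)\leq\mf L_\mu(b)+D$.
\end{definition}

We use the same notation for weighted spaces. For a region $X$ we abbreviate $\mf A_\mu(X):=\mf A_\mu(\mc C(X))$ and $\mf D_\mu(X):=\mf D_\mu(\mc C(X))$. We can now state the two results behind \eqref{E:legendre-intro}.

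\begin{theorem}[Locality and bounded depth]
\label{T:local}
Let $X$ be a region with metric $g$. Then $\mf A_\mu(X)<\infty$ for all $\mu>0$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item Let $X$ be the union of regions $X_1,\dots,X_k$ with disjoint interiors, and let $W=\mc H^n(\mathrm{int}X\cap\bigcup_i\partial X_i)$. Then
\[\sum_i\mf A_\mu(X_i)\leq\mf A_\mu(X)\leq\sum_i\mf A_\mu(X_i)+W.\]
\item There is $D=D(X,g)$ such that $\mf D_\mu(X,g')<D$ for all $\mu>0$ and all Riemannian metrics $g'\leq2g$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Legendre formula]
\label{T:legendre}
Let $D=D(M,g)$ be as above. For all $p\geq1$ and all Riemannian metrics $g'\leq2g$,
\[\omega_p(M,g')\leq\inf_{\mu>0}\big(\mf A_\mu(M,g')+\mu p\big)\leq\omega_p(M,g')+D.\]
\end{theorem}

\section{Equivalence of two formulations}
\label{S:equiv}

In this section we describe the widths by singular chains. We use two standard facts.
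\begin{itemize}
\item With the $L^1$ topology on $\mc C(M)$, the boundary map $\mc C(M)\to\mc Z_n(M,\partial M;\mb Z_2)$ is a double cover with deck transformation $T$ and characteristic class $\bar\lambda$; see \cite[\S2.5]{LMN}.
\item The value of $\omega_p$ is unchanged if one uses only $p$-sweepouts that are continuous in the mass norm. This follows from the discretization and interpolation theorems \cite[Theorems 2.10, 2.11 and Proposition 2.12]{LMN}; see also \cite[Theorems 4.12 and 4.14]{LZ} and the proof of \cite[Proposition 7.3]{GLWZ}.
\end{itemize}
Note that $P(E\triangle E')$ is the mass of the difference of the relative boundaries of $E$ and $E'$. Hence the lifts of a mass continuous map are continuous for the metric \eqref{E:metric}. Note also that a mass continuous map on a compact domain has no concentration of mass.

A \emph{$p$-tower} is a sequence $z_0,\dots,z_p$ of singular chains in $\mc C(M)$, with $z_k$ of degree $k$, such that
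\begin{equation}
\label{E:tower}
\aug(z_0)=1,\qquad\partial z_{k+1}=(1+T)z_k\quad\text{for }0\leq k<p.
\end{equation}

\begin{proposition}
\label{P:tower}
The width $\omega_p(M,g)$ is the infimum of $\max_kP(z_k)$ over all $p$-towers.
\end{proposition}

\begin{proof}
Let $\pi:\wti Y\to Y$ be a double cover with deck transformation $T$ and class $\lambda\in H^1(Y)$. There is a short exact sequence of singular chain complexes
\[0\to S(Y)\to S(\wti Y)\xrightarrow{\pi_\#}S(Y)\to0,\]
whose first map sends a simplex to the sum of its two lifts. Its connecting homomorphism is the cap product with $\lambda$. Thus, given a $p$-cycle $c$ in $Y$, we can choose $z_p$ with $\pi_\#z_p=c$ and solve $\partial z_{k+1}=(1+T)z_k$ successively for $k=p-1,\dots,0$. For any solution, $\pi_\#z_k$ is a cycle representing $\lambda^{p-k}\cap[c]$. In particular
\begin{equation}
\label{E:pairing}
\aug(z_0)=\langle\lambda^p,[c]\rangle.
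\end{equation}

Let $\Phi$ be a mass continuous $p$-sweepout with domain $Y$. It lifts to an equivariant continuous map $\wti Y\to\mc C(M)$, where $\wti Y$ is the double cover with class $\lambda=\Phi^*\bar\lambda$. Choose $c$ with $\langle\lambda^p,[c]\rangle=1$. The images of the chains $z_k$ form a $p$-tower with weights at most $\sup\mf M(\Phi)$.

Conversely, given a $p$-tower, apply \eqref{E:pairing} to the cover $\mc C(M)\to\mc C(M)/T$. The cycle $\pi_\#z_p$ pairs non-trivially with the pull-back of $\bar\lambda^p$. Gluing its simplices gives a map from a finite complex to $\mc C(M)/T$. Composing with the boundary map, we obtain a mass continuous $p$-sweepout of mass at most $P(z_p)$.
\end{proof}

\section{Product Theorem}
\label{S:product}

Our goal in this section is Theorem \ref{T:product}. We fix $\mu>0$ and omit it from the notation. A linear map $f$ between weighted complexes has \emph{loss} $a$ if $P(fx)\leq P(x)+a$ for all $x$. We use the same word for linear operators on $K(S)$, with $\mf L$ in place of $P$.

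\subsection{Comparison}

By a \emph{morphism} we mean a chain map that commutes with $T$ and preserves $\aug$.

\begin{lemma}
\label{L:compare}
Let $f:S\to S'$ be a morphism with loss $a\geq0$. Then $\mf A(S')\leq\mf A(S)+a$. Suppose also that $f':S'\to S$ is a morphism with loss $a'\geq0$, and that $f'f$ is chain homotopic to the identity by a homotopy $H$ that commutes with $T$ and has loss $a+a'$. Then $\mf D(S)\leq\mf D(S')+a+a'$.
\end{lemma}

\begin{proof}
The maps $f$, $f'$ and $H$ act on sequences term by term. The first two commute with $d$, and $dH+Hd=1+f'f$. The first claim is then clear. For the second, let $b\in K(S)$ be an even cycle and let $D>\mf D(S')$. Write $fb=dy$ with $\mf L(y)\leq\mf L(b)+a+D$. Then $b=d(f'y+Hb)$, and $\mf L(f'y+Hb)\leq\mf L(b)+a+a'+D$.
\end{proof}

\subsection{Contraction onto an optimal cycle}

We identify $K(S)$ with the space of formal sums of basis elements that have only finitely many terms above each level of $\mf L$. A series $\sum v_j$ in $K(S)$ converges whenever $\mf L(v_j)\to-\infty$. Operators with finite loss commute with such sums.

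\begin{lemma}
\label{L:contract}
Suppose that $\mf A(S)$ and $\mf D(S)$ are finite, and let $\eta>0$. There are an odd cycle $\iota$, a linear functional $\chi:K(S)\to\mb Z_2$ and a linear operator $h$ on $K(S)$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\mf L(\iota)\leq\mf A(S)+\eta$;
\item $\chi\circ d=0$, and $\chi(z)=1$ implies $\mf L(z)\geq\mf A(S)-\eta$;
\item $h$ has loss $\mf D(S)+4\eta$, and $dh+hd=1+\pi$, where $\pi z:=\chi(z)\iota$.
\end{enumerate}
In particular, $\pi$ has loss $2\eta$ and $d\pi=\pi d=0$.
\end{lemma}

\begin{proof}
Let $Z$ be the space of cycles. We first construct a linear projection $q:K(S)\to Z$ with loss $\eta$. For $j\in\mb Z$ put $K^j=\{\mf L\leq j\eta\}$. Choose a basis of the image of $Z\cap K^j$ in $K^j/K^{j-1}$, and extend it to a basis of $K^j/K^{j-1}$. Lift the first group of vectors to $Z\cap K^j$ and the others to $K^j$, and call the set of all lifts $B_j$.

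By successive subtraction, each $z\in K^j$ has a unique expansion $z=\sum_{i\leq j}v_i$, where $v_i$ is a finite sum of elements of $B_i$. If $z\in Z$, then every remainder lies in $Z$, so only vectors from $Z$ occur. Let $qz$ be the sum of those vectors in the expansion of $z$ that belong to $Z$. Then $q$ is a linear projection onto $Z$ and preserves each $K^j$. Hence it has loss $\eta$.

Choose an odd cycle $\iota$ satisfying (i), and put $\chi:=\aug\circ\,q$. Since $q\,dz=dz$ is even, $\chi\circ d=0$. If $\chi(z)=1$, then $qz$ is an odd cycle, so $\mf A(S)\leq\mf L(z)+\eta$. This proves (ii).

Every even cycle $b$ has the form $dy$. Define $s(b):=(1+q)y$. This does not depend on $y$, because $1+q$ vanishes on $Z$. Hence $s$ is linear and $ds(b)=b$. Choosing $y$ with $\mf L(y)\leq\mf L(b)+\mf D(S)+\eta$ shows that $s$ has loss $\mf D(S)+2\eta$. For every $z$, the cycle $qz+\pi z$ is even, so we can set
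\[hz:=s(qz+\pi z).\]
Then $h$ has loss $\mf D(S)+4\eta$. Finally, $dhz=qz+\pi z$ and $hdz=s(dz)=z+qz$, which proves (iii).
\end{proof}

\subsection{Products}

The tensor product $S\otimes S'$ of weighted complexes is a weighted complex, with involution $T\otimes T'$ and weights $P(\sigma\otimes\sigma')=P(\sigma)+P'(\sigma')$.

\begin{proposition}
\label{P:tensor}
If $S$ and $S'$ have finite penalized width and finite depth, then
\[\mf A(S\otimes S')=\mf A(S)+\mf A(S'),\qquad\mf D(S\otimes S')\leq\max\{\mf D(S),\mf D(S')\}.\]
\end{proposition}

\begin{proof}
For basis elements we have $\mf L(\sigma\otimes\sigma')=\mf L(\sigma)+\mf L(\sigma')$. Hence $u\otimes u'\in K(S\otimes S')$ is defined for $u\in K(S)$ and $u'\in K(S')$, and its level is $\mf L(u)+\mf L(u')$. If $f$ and $f'$ are operators with finite losses $a$ and $a'$, then $f\otimes f'$ is defined on basis elements and extends by summation to an operator with loss $a+a'$. It satisfies $(f\otimes f')(u\otimes u')=fu\otimes f'u'$.

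\vspace{0.5em}
{\bf Step I: Untwisting the differential.}
Write $T_1=T\otimes1$ and $T_2=1\otimes T'$. The differential of $K(S\otimes S')$ is $d=\partial+1+T_1T_2$. Consider also
\[\wti d:=d\otimes1+1\otimes d=\partial+T_1+T_2,\]
and define $(\tau z)_k:=T_1^kz_k$. Since $T_1^{k+1}(T_1+T_2)=T_1^k(1+T_1T_2)$, we have
\[d\tau=T_1\tau\wti d.\]
The bijections $\tau$ and $T_1$ preserve $\mf L$ and $\aug$, and $T_1$ commutes with $d$. Therefore $\mf A(S\otimes S')$ and $\mf D(S\otimes S')$ can be computed with $\wti d$ in place of $d$.

\vspace{0.5em}
{\bf Step II: The product contraction.}
Fix $\eta>0$. Let $(\iota,\chi,\pi,h)$ and $(\iota',\chi',\pi',h')$ be given by Lemma \ref{L:contract} for $S$ and $S'$. The operator
\[H:=h\otimes1+\pi\otimes h'\]
has loss $\max\{\mf D(S),\mf D(S')\}+6\eta$, and
\[\wti dH+H\wti d=(1+\pi)\otimes1+\pi\otimes(1+\pi')=1+\pi\otimes\pi'.\]
The image of $\pi\otimes\pi'$ is spanned by the odd cycle $\iota\otimes\iota'$. So for any $\wti d$-cycle $z$, comparing parities gives
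\begin{equation}
\label{E:decomp}
(\pi\otimes\pi')z=\aug(z)\,\iota\otimes\iota',\qquad z=\wti dHz+\aug(z)\,\iota\otimes\iota'.
\end{equation}

If $z$ is even, \eqref{E:decomp} gives the depth estimate up to $6\eta$. If $z$ is odd, \eqref{E:decomp} shows that $z$ contains a basis element $\sigma\otimes\sigma'$ with $\chi(\sigma)=\chi'(\sigma')=1$. Hence $\mf L(z)\geq\mf A(S)+\mf A(S')-2\eta$. On the other hand, $\mf L(\iota\otimes\iota')\leq\mf A(S)+\mf A(S')+2\eta$. Letting $\eta\to0$ finishes the proof.
\end{proof}

A product of weighted spaces carries the diagonal involution and the sum of the weights.

\begin{theorem}[Product Theorem]
\label{T:product}
Let $\mc C_1,\dots,\mc C_k$ be weighted spaces with finite penalized width and finite depth. Then
\[\mf A\Big(\prod_i\mc C_i\Big)=\sum_i\mf A(\mc C_i),\qquad\mf D\Big(\prod_i\mc C_i\Big)\leq\max_i\mf D(\mc C_i).\]
\end{theorem}

\begin{proof}
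By induction we may assume that $k=2$. Let $S$, $S^1$ and $S^2$ be the singular complexes of $\mc C_1\times\mc C_2$, $\mc C_1$ and $\mc C_2$. The Eilenberg--Zilber theorem provides chain maps
\[\nabla:S^1\otimes S^2\to S,\qquad AW:S\to S^1\otimes S^2,\]
and a homotopy from $\nabla\circ AW$ to the identity, all natural in the pair of spaces. By naturality they commute with the involutions, and $\nabla$ has loss $0$. For the same reason, $AW$ and the homotopy send a simplex $\sigma=(\sigma_1,\sigma_2)$ to chains of weight at most $P_1(\sigma_1)+P_2(\sigma_2)$. This number is at most $P(\sigma)+\eta$ if $P_1$ varies by at most $\eta$ on $\sigma_1$.

Cover $\mc C_1\times\mc C_2$ by the invariant open sets $\{|P_1-a|<\eta/2\}$, $a\in\mb R$. Iterated barycentric subdivision gives a chain map $\rho$ from $S$ to the chains subordinate to this cover, and a homotopy from $\rho$ to the identity \cite[Proposition 2.21]{Hat}. Both commute with $T$ and send each simplex to a chain supported in its image. So both have loss $0$.

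It follows that $f=AW\circ\rho$ is a morphism with loss $\eta$, and that $\nabla f$ is equivariantly homotopic to the identity with loss $\eta$. Lemma \ref{L:compare} gives
\[\mf A(S)\leq\mf A(S^1\otimes S^2)\leq\mf A(S)+\eta,\qquad\mf D(S)\leq\mf D(S^1\otimes S^2)+\eta.\]
We conclude by Proposition \ref{P:tensor}, letting $\eta\to0$.
\end{proof}

\section{Depth estimates}
\label{S:depth}

In this section we prove Theorems \ref{T:local} and \ref{T:legendre}.

\subsection{Small regions and cutting}

\begin{lemma}
\label{L:small}
Let $X$ be a region and $0\leq w<\mu$. Suppose that there is a homotopy from the identity of $\mc C(X)$ to the constant map $\emptyset$, not necessarily equivariant, along which $P$ never exceeds its initial value by more than $w$. Then $\mf A_\mu(X)=\mf D_\mu(X)=0$.
\end{lemma}

\begin{proof}
By the homotopy, every reduced singular cycle $x$ bounds a chain of weight at most $P(x)+w$.

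Let $z_0$ be the point $\emptyset$. Inductively, $(1+T)z_k$ is a reduced cycle, so we can choose $z_{k+1}$ with $\partial z_{k+1}=(1+T)z_k$ and $P(z_{k+1})\leq(k+1)w$. This defines an odd cycle $z\in K_\mu$ with $\mf L_\mu(z)=0$.

Now let $b$ be an even cycle. Put $y_0=0$, and choose $y_{k+1}$ inductively so that
\[\partial y_{k+1}=b_k+(1+T)y_k,\qquad P(y_{k+1})\leq\max\{P(b_k),P(y_k)\}+w.\]
This is possible because $b_k+(1+T)y_k$ is a reduced cycle. For $k=0$ this holds since $b$ is even. For $k\geq1$ its boundary is $(1+T)b_{k-1}+(1+T)b_{k-1}=0$. We obtain $dy=b$ and
\[P(y_k)-\mu k\leq\max_{j<k}\big(P(b_j)-\mu j-(k-j)(\mu-w)\big).\]
The right hand side tends to $-\infty$ and is at most $\mf L_\mu(b)$. Hence $y\in K_\mu$ and $\mf L_\mu(y)\leq\mf L_\mu(b)$.
\end{proof}

\begin{lemma}
\label{L:cut}
Let $X$, $X_i$ and $W$ be as in Theorem \ref{T:local}(i). Suppose that all $\mf A_\mu(X_i)$ and $\mf D_\mu(X_i)$ are finite. Then the inequalities of Theorem \ref{T:local}(i) hold, and
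\begin{equation}
\label{E:depth-cut}
\mf D_\mu(X)\leq\max_i\mf D_\mu(X_i)+W.
\end{equation}
\end{lemma}

\begin{proof}
The restriction $E\mapsto(E\cap X_i)_i$ is an equivariant continuous bijection from $\mc C(X)$ to $\prod_i\mc C(X_i)$. The perimeter measure of $E$ is a restriction of $\mc H^n$. So, writing $P_i$ for the perimeter in the interior of $X_i$, we have
\[\sum_iP_i(E\cap X_i)\leq P(E)\leq\sum_iP_i(E\cap X_i)+W.\]
The trace inequality on each cell also gives
\[P(G)\leq C\sum_i\big(P_i(G\cap X_i)+\vol(G\cap X_i)\big).\]
Applied to $G=E\triangle E'$, this shows that the inverse bijection is continuous. Thus we have mutually inverse morphisms with losses $0$ and $W$. The lemma follows from Lemma \ref{L:compare} and Theorem \ref{T:product}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local}]
First let $X=\varphi([0,1]^{n+1})$ be a cell with a metric $g'\leq2g$. By a \emph{subcell of generation $j$} we mean the image under $\varphi$ of a dyadic cube of side $2^{-j}$. There is a constant $C_0$, depending only on $n$ and on the Lipschitz constant of $\varphi$ with respect to $g$, such that every subcell $V$ of generation $j$ has two properties:
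\begin{itemize}
\item the walls between its $2^{n+1}$ children have area at most $C_02^{-jn}$;
\item it admits a homotopy as in Lemma \ref{L:small} with $w=C_02^{-jn}$.
\end{itemize}
The second property is Lemma \ref{L:hilbert}, after rescaling.

Fix $\mu>0$, and choose $J$ with $C_02^{-Jn}<\mu$. Subcells of generation $J$ have penalized width and depth zero by Lemma \ref{L:small}. We now apply Lemma \ref{L:cut} by descending induction on $j$. It shows that every subcell $V$ of generation $j\leq J$ satisfies
\[\mf A_\mu(V)<\infty,\qquad\mf D_\mu(V)\leq C_0\sum_{i=j}^{J-1}2^{-in}.\]
In particular $\mf D_\mu(X)\leq2C_0$, independently of $\mu$.

A general region is a finite union of cells. One more application of Lemma \ref{L:cut} gives the finiteness of $\mf A_\mu(X)$ and (ii). The finiteness hypotheses of that lemma therefore always hold, and (i) follows.
\end{proof}

\subsection{The Legendre formula}

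\begin{proof}[Proof of Theorem \ref{T:legendre}]
We work with the metric $g'$. The first $p+1$ terms of an odd cycle $z\in K_\mu$ form a $p$-tower with weights at most $\mf L_\mu(z)+\mu p$. So the first inequality follows from Proposition \ref{P:tower}.

For the second, let $z_0,\dots,z_p$ be a $p$-tower with weights at most $L$. Extend it by zero to a sequence $z$, which is odd and lies in every $K_\mu$. Put $b:=dz$. This is an even cycle. By \eqref{E:tower}, its only possibly non-zero term is $b_p=(1+T)z_p$. Hence
\[\mf L_\mu(b)\leq L-\mu p\qquad\text{for all }\mu>0.\]
Call $y\in K_\mu$ a \emph{$\mu$-filling} if
\[dy=b\qquad\text{and}\qquad\mf L_\mu(y)\leq L+D-\mu p.\]
By Theorem \ref{T:local}(ii), there is a $\mu$-filling for every $\mu>0$. If $\mu p\leq D$, then $z$ itself is an odd $\mu$-filling. If $\mu p>L+D$, then there is no odd $\mu$-filling, because odd elements have non-negative level.

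Fix $\eta\in(0,D/p]$. Let $\mu$ be the largest positive integer multiple of $\eta$ for which there is an odd $\mu$-filling $y$. Put $\mu'=\mu+\eta$, and let $y'$ be a $\mu'$-filling. By the choice of $\mu$, it is even. We have $K_\mu\subset K_{\mu'}$ and $\mf L_{\mu'}(y)\leq\mf L_\mu(y)$. Thus $y+y'$ is an odd cycle in $K_{\mu'}$, and
\[\mf A_{\mu'}(M)\leq\mf L_{\mu'}(y+y')\leq L+D-\mu p=L+D+\eta p-\mu'p.\]
Letting $\eta\to0$ gives $\inf_\mu(\mf A_\mu(M)+\mu p)\leq L+D$. We conclude by taking the infimum over towers and using Proposition \ref{P:tower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:concave}]
An infimum of affine functions of $p$ is concave, so the first claim follows from Theorem \ref{T:legendre}. For the second, divide $M$ into evenly covered cells and lift them to $M'$. Theorem \ref{T:local}(i) shows that $\mf A_\mu(M')-k\mf A_\mu(M)$ is bounded independently of $\mu$. Now apply Theorem \ref{T:legendre} to $M'$ with $kp$ parameters and to $M$ with $p$ parameters.
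\end{proof}

\section{The Weyl law}
\label{S:weyl}

It remains to compute $\mf A_\mu$. We write
\[t:=\mu^{-1/n}\]
throughout this section. Three properties follow directly from the definition. The invariant $\mf A_\mu$ is non-increasing in $\mu$. If $X\subset X'$ are regions, then $\mf A_\mu(X)\leq\mf A_\mu(X')$, by restriction. Finally, if $P$ and $P'$ are the perimeters for two metrics on $X$, then
\begin{equation}
\label{E:scale}
P'\leq\theta P\quad\Longrightarrow\quad\mf A_\mu(X,P')\leq\theta\,\mf A_{\mu/\theta}(X,P),
\end{equation}
with equality if $P'=\theta P$.

\subsection{Euclidean regions}

We write $|X|$ for the Euclidean volume of $X$ and $|\partial X|$ for the area of its boundary. A \emph{tile} is a compact convex polytope whose congruent copies tile $\mb R^{n+1}$. Every parallelepiped is a tile.

\begin{proposition}
\label{P:tile}
There is a constant $\beta=\beta(n)>0$ such that every tile $R$ satisfies
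\[\beta|R|\,t-|\partial R|\leq\mf A_\mu(R)\leq\beta|R|\,t\qquad\text{for all }\mu>0.\]
\end{proposition}

\begin{proof}
Let $Q_s=[0,s]^{n+1}$. In a tiling by copies of $R$, the number of tiles contained in $Q_s$ and the number of tiles meeting $Q_s$ are both $(1+o(1))s^{n+1}/|R|$ as $s\to\infty$. Monotonicity and Theorem \ref{T:local}(i) give
\[\frac{\mf A_\mu(R)}{|R|}\leq\liminf_{s\to\infty}\frac{\mf A_\mu(Q_s)}{s^{n+1}}\leq\limsup_{s\to\infty}\frac{\mf A_\mu(Q_s)}{s^{n+1}}\leq\frac{\mf A_\mu(R)+|\partial R|}{|R|}.\]
Taking for $R$ larger and larger cubes shows that the limit exists and is finite. Call it $\beta$ when $\mu=1$. By \eqref{E:scale} we have $\mf A_\mu(Q_s)=\mu\,\mf A_1(Q_{ts})$, so the limit for general $\mu$ is $\beta\mu t^{n+1}=\beta t$. This proves the inequalities.

If $\beta$ were zero, Theorems \ref{T:local}(i) and \ref{T:legendre} would show that the widths of the standard flat torus are bounded. This contradicts \eqref{E:weyl}.
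\end{proof}

\begin{lemma}
\label{L:sandwich}
Let $U^-\subset V\subset U^+$ be Euclidean regions with $|U^+|-|U^-|\leq v$. Suppose that each of $U^\pm$ is a finite union of parallelepipeds with disjoint interiors, whose boundaries have total area at most $\sigma$. Then
\[\big|\mf A_\mu(V)-\beta|V|t\big|\leq\sigma+\beta vt.\]
\end{lemma}

\begin{proof}
By Theorem \ref{T:local}(i) and Proposition \ref{P:tile},
\[\beta|U^-|t-\sigma\leq\mf A_\mu(U^-)\leq\mf A_\mu(V)\leq\mf A_\mu(U^+)\leq\beta|U^+|t+\sigma.\qedhere\]
\end{proof}

\subsection{Curved cells}

Fix a decomposition of $M$ into cells. For $r=2^{-j}$, an \emph{$r$-cell} is a subcell of generation $j$ of one of them. There are at most $Cr^{-(n+1)}$ of these, and each has boundary area at most $Cr^n$. From now on, constants depend only on $(M,g)$ and this decomposition.

\begin{lemma}
\label{L:curved}
There is $r_0>0$ such that every $r$-cell $V$ with $r\leq r_0$ satisfies
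\[\big|\mf A_\mu(V)-\beta\vol(V)t\big|\leq C(r^n+r^{n+3}t)\qquad\text{for all }\mu>0.\]
\end{lemma}

\begin{proof}
Use normal coordinates centered at a vertex of $V$. On $V$, the metric $g$ agrees with the Euclidean metric up to a factor $1+O(r^2)$. By \eqref{E:scale}, it is enough to prove the estimate for the Euclidean metric. We will apply Lemma \ref{L:sandwich} with $\sigma=Cr^n$ and $v=Cr^{n+3}$.

The existence of suitable $U^\pm$ is unaffected by a uniformly bi-Lipschitz linear map, apart from the value of $C$. So we may assume that $V=\psi([0,r]^{n+1})$, where $\psi(0)=0$, $D\psi(0)=\mathrm{Id}$ and $|D^2\psi|\leq C$. For a large fixed $\Lambda$ and small $r$,
\[R^-:=[\Lambda r^2,r-\Lambda r^2]^{n+1}\subset V\subset[-\Lambda r^2,r+\Lambda r^2]^{n+1}=:R^+.\]
The hyperplanes containing the faces of $R^-$ divide $R^+$ into $3^{n+1}$ boxes. These are $R^-$ itself, one \emph{slab} over each face of $R^-$, and the remaining \emph{edge boxes}. An edge box has at least two sides of length $2\Lambda r^2$, so its volume is at most $Cr^{n+3}$.

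Inside a slab, $V$ is the region between the face of $R^-$ and a graph over that face. The graph has height comparable to $r^2$ and Lipschitz constant at most $Cr$. Divide the face into at most $Cr^{-n}$ cubes of side comparable to $r^2$. Over each of these cubes take the highest box below the graph and the lowest box reaching above it. Their heights differ by at most $Cr^3$, and each has boundary area at most $Cr^{2n}$.

Let $U^-$ consist of $R^-$ and the boxes of the first kind. Let $U^+$ consist of $R^-$, the boxes of the second kind, and the edge boxes. Then $U^-\subset V\subset U^+$, the volumes differ by at most $Cr^{n+3}$, and the total boundary area is at most $Cr^n$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

\textbf{Step one: The penalized width of $M$.} We claim that
\begin{equation}
\label{E:A-asymp}
\big|\mf A_\mu(M)-\beta\vol(M)t\big|\leq Ce(t)\qquad\text{for all }t>0,
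\end{equation}
where $e(t)=1+t^{1/3}$ in case (i), $e(t)=\log(2+t)$ in case (ii), and $e(t)=1$ in case (iii).

In case (i), we sum Lemma \ref{L:curved} over all $r$-cells and use Theorem \ref{T:local}(i). The error is at most $C(r^{-1}+r^2t)$. Taking $r$ comparable to $\min\{r_0,t^{-1/3}\}$ gives \eqref{E:A-asymp}.

In case (ii), fix a decomposition of $M$ into cells that are isometric to Euclidean cells of diameter less than $1$. By Theorem \ref{T:local}(i), it is enough to treat one such cell $V$. For each $i\geq0$, at most $C2^{in}$ dyadic cubes of side $2^{-i}$ meet $\partial V$. Choose $j\geq0$ with $2^j$ comparable to $2+t$, and large enough that $V$ contains a dyadic cube of side $2^{-j}$. Let $U^-$ be the union of the maximal dyadic cubes of side at least $2^{-j}$ contained in $V$. Let $U^+$ be obtained by adding the remaining dyadic cubes of side $2^{-j}$ that meet $V$. The parent of a maximal cube meets $\partial V$, so the cubes of each size have total boundary area at most $C$. Lemma \ref{L:sandwich} thus applies with $\sigma=C(j+1)$ and $v=C2^{-j}$, and gives \eqref{E:A-asymp}.

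In case (iii), a Dirichlet fundamental domain $R\subset\mb R^{n+1}$ of $M$ is a tile. Divide it into simplices small enough to embed in $M$. Theorem \ref{T:local}(i), applied to $R$ and to $M$, shows that $|\mf A_\mu(M)-\mf A_\mu(R)|\leq C$. Now \eqref{E:A-asymp} follows from Proposition \ref{P:tile}.

\vspace{2mm}
\textbf{Step two: The Legendre transform.} The function $t\mapsto\beta\vol(M)t+pt^{-n}$ has minimum value
\[m_p:=(n+1)\Big(\frac{\beta\vol(M)}{n}\Big)^{\frac n{n+1}}p^{\frac1{n+1}},\]
attained at a fixed multiple of $p^{\frac1{n+1}}$. Evaluating at this point, Theorem \ref{T:legendre} and \eqref{E:A-asymp} give $\omega_p\leq m_p+Ce(p^{\frac1{n+1}})$.

For the lower bound, let $\Lambda$ be a large constant independent of $p$. If $t\geq\Lambda p^{\frac1{n+1}}$, then $\mf A_\mu(M)\geq\frac12\beta\vol(M)t\geq m_p$, because $e(t)=o(t)$. If $t\leq\Lambda p^{\frac1{n+1}}$, then
\[\mf A_\mu(M)+\mu p\geq m_p-Ce(\Lambda p^{\frac1{n+1}}).\]
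By Theorem \ref{T:legendre}, we conclude that $|\omega_p-m_p|\leq Ce(p^{\frac1{n+1}})$. Comparison with \eqref{E:weyl} identifies
\[\alpha(n)=(n+1)\big(\beta(n)/n\big)^{\frac n{n+1}},\]
and the proof is complete.\qed

\section{Effective density of free boundary minimal hypersurfaces}
\label{S:density}

\subsection{Perturbation of the widths}

We first show that enlarging the metric in a ball raises all sufficiently high widths. The proof uses locality directly, so the remainder of Theorem \ref{T:main}(i) does not enter.

\begin{proposition}
\label{P:increase}
There are constants $c,C>0$, depending only on $(M,g)$, with the following property. Let $\epsilon,\delta\in(0,1]$. Suppose that $g\leq g'\leq2g$ on $M$ and that $g'\geq(1+\epsilon)g$ on a ball $B_\delta(x)$. Then
\[\omega_p(M,g')-\omega_p(M,g)\geq c\,\epsilon\,\delta^{n+1}p^{\frac1{n+1}}-C\qquad\text{for all }p\geq1.\]
\end{proposition}

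\begin{proof}
Choose an $r$-cell $V\subset B_\delta(x)$ with $c\delta\leq r\leq\frac12$, and let $V'$ be the union of the other $r$-cells. On $V$, the perimeter for $g'$ is at least $(1+\epsilon)^{n/2}\geq1+\epsilon/3$ times the perimeter for $g$. By \eqref{E:scale} and monotonicity in $\mu$,
\[\mf A_\mu(V,g')\geq(1+\epsilon/3)\mf A_\mu(V,g),\qquad\mf A_\mu(V',g')\geq\mf A_\mu(V',g).\]
The cell $V$ is uniformly bi-Lipschitz to a cube of side $r$. So \eqref{E:scale} and Proposition \ref{P:tile} give $\mf A_\mu(V,g)\geq c\delta^{n+1}\mu^{-1/n}-C$. Applying Theorem \ref{T:local}(i) to $M=V\cup V'$ for both metrics, we obtain
\begin{equation}
\label{E:gain}
\mf A_\mu(M,g')\geq\mf A_\mu(M,g)+c\epsilon\delta^{n+1}\mu^{-1/n}-C.
\end{equation}

Choose $\Lambda>1$ so that $\omega_p(M,g)\leq(\Lambda-1)p^{\frac1{n+1}}$ for all $p$. If $\mu p\geq\Lambda p^{\frac1{n+1}}$, then
\[\mf A_\mu(M,g')+\mu p\geq\omega_p(M,g)+p^{\frac1{n+1}}.\]
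Otherwise $\mu^{-1/n}\geq\Lambda^{-1/n}p^{\frac1{n+1}}$. In this case \eqref{E:gain} and the first inequality of Theorem \ref{T:legendre} give
\[\mf A_\mu(M,g')+\mu p\geq\omega_p(M,g)+c\epsilon\delta^{n+1}p^{\frac1{n+1}}-C.\]
Taking the infimum over $\mu$ and using the second inequality of Theorem \ref{T:legendre} proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{T:closing}}

We use the following results, valid for $3\leq(n+1)\leq7$. For closed manifolds, see also \cite{IMN,Sharp,Whi}.
\begin{enumerate}[label=(\alph*)]
\item For every metric and every $p$, there are disjoint FBMHs $\Sigma_j$ and positive integers $m_j$ with $\omega_p=\sum_jm_j\area(\Sigma_j)$ and $\sum_j\Index(\Sigma_j)\leq p$ \cite[Proposition 7.3]{GLWZ}.
\item Bumpy metrics are dense in the smooth topology \cite[Theorem 9]{ACS}. A bumpy metric has at most countably many FBMHs \cite[Proposition 5.3]{GLWZ}.
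\item Let $\Sigma_i$ be FBMHs for smoothly converging metrics, with uniform bounds on area and index. Then a subsequence converges as varifolds, possibly with multiplicity, to a FBMH for the limit metric that satisfies the same bounds. See \cite[Theorem 1.1]{GWZ} and the proof of \cite[Theorem 6.3]{GLWZ}. By the monotonicity formula, the supports converge in the Hausdorff distance.
\end{enumerate}

By Proposition \ref{P:increase}, we can choose an integer $p\leq(C\epsilon^{-1}\delta^{-(n+1)})^{n+1}$ such that
\[\omega_p(M,(1+\epsilon\phi)g)>\omega_p(M,g).\]
From here we follow the argument of Irie, Marques and Neves \cite{IMN}. Let $g_i\to g$ be bumpy metrics. Since $\omega_p$ is continuous in the metric, for large $i$ the continuous function $s\mapsto\omega_p(M,(1+s\phi)g_i)$ is not constant on $[0,\epsilon]$. By (b), the finite sums of areas of FBMHs for $g_i$, with integer multiplicities, form a countable set. So there is $t_i\in[0,\epsilon]$ for which $\omega_p(M,(1+t_i\phi)g_i)$ is not such a sum.

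Apply (a) to the metric $(1+t_i\phi)g_i$. A hypersurface given by (a) that is disjoint from $\spt\phi$ is also a FBMH for $g_i$, with the same area. Hence at least one of them, say $\Sigma_i$, intersects $\spt\phi$. For large $i$ it satisfies
\[\Index(\Sigma_i)\leq p,\qquad\area(\Sigma_i)\leq\omega_p(M,3g)\leq Cp^{\frac1{n+1}}.\]
Pass to a subsequence with $t_i\to t$, and apply (c). The limit is a FBMH for $(1+t\phi)g$ that intersects $\spt\phi$ and satisfies the same bounds. A connected component that intersects $\spt\phi$ is the desired hypersurface.\qed

\appendix
\section{A mass continuous contraction}

Sweeping a cube by parallel hyperplanes is not continuous for the metric \eqref{E:metric}. We use instead the ordering of dyadic cubes that underlies the construction of space-filling curves.

\begin{lemma}
\label{L:hilbert}
Let $Q=[0,1]^{n+1}$. There are sets $H_s\subset Q$, $s\in[0,1]$, with $H_0=Q$, $H_1=\emptyset$ and Euclidean perimeter at most $C(n)$, such that the map $(E,s)\mapsto E\cap H_s$ is continuous from $\mc C(Q)\times[0,1]$ to $\mc C(Q)$.
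\end{lemma}

The topology of $\mc C(Q)$ does not depend on the Riemannian metric on $Q$, and $P(E\cap H_s)\leq P(E)+P(H_s)$ for every such metric. So this lemma provides the homotopies used in Section \ref{S:depth}.

\begin{proof}
Put $N=2^{n+1}$, and order the $N$ children of each dyadic cube. This matches the dyadic cubes of side $2^{-i}$ with the intervals $[kN^{-i},(k+1)N^{-i}]$, in a way that preserves measure and inclusion. For $0\leq s\leq s'\leq1$, let $H_{s,s'}$ be the union of the cubes matched with the maximal such intervals contained in $[s,s']$. There are at most $2N$ of these cubes of each size. Put $H_s:=H_{s,1}$. Up to null sets, $H_s$ is the disjoint union of $H_{s,s'}$ and $H_{s'}$. The perimeter of $H_s$ is at most $C\sum_i2^{-in}\leq C(n)$.

Let $G\in\mc C(Q)$, and let $R$ be a dyadic cube of side $2^{-i}$. The perimeter of $G\cap R$ in $\mb R^{n+1}$ is the sum of $P(G;\mathrm{int}R)$ and the integral of the trace of $G$ over $\partial R$. This integral is at most $|\partial R|$. By the trace inequality, it is also at most $C(P(G;\mathrm{int}R)+2^i|G|)$. Summing over the cubes $R$ that make up $H_{s,s'}$, we get
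\begin{equation}
\label{E:appendix}
P(G\cap H_{s,s'})\leq C\sum_RP(G;\mathrm{int}R)+C\sum_{i\geq j}\min\{2^{-in},2^i|G|\}
\end{equation}
whenever $s'-s\leq N^{-j}$.

Taking $G=E\triangle E'$, $s'=1$ and $j=0$ in \eqref{E:appendix} shows that $E\mapsto E\cap H_s$ is continuous, uniformly in $s$. Now fix $E$ and take $G=E$. If $s'-s\leq N^{-j}$, then $H_{s,s'}$ lies in at most two cubes of side $2^{-j}$. The perimeter measure of $E$ is finite and has no atoms, so the right hand side of \eqref{E:appendix} tends to zero as $j\to\infty$. Hence $s\mapsto E\cap H_s$ is continuous. Together, these two statements give joint continuity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP}
L. Ambrosio, N. Fusco, and D. Pallara.
\newblock {\em Functions of bounded variation and free discontinuity problems}.
\newblock Oxford University Press, 2000.

\bibitem{ACS}
L. Ambrozio, A. Carlotto, and B. Sharp.
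\newblock Compactness analysis for free boundary minimal hypersurfaces.
\newblock {\em Calc. Var. Partial Differential Equations}, 57:22, 2018.

\bibitem{CM}
O. Chodosh and C. Mantoulidis.
\newblock The $p$-widths of a surface.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 137:245--342, 2023.

\bibitem{Cou}
R. Courant.
\newblock \"Uber die Eigenwerte bei den Differentialgleichungen der mathematischen Physik.
\newblock {\em Math. Z.}, 7:1--57, 1920.

\bibitem{DRH}
A. De Rosa and A. Halavati.
\newblock The anisotropic Weyl law and Grassmannian equidistribution.
\newblock {\em arXiv:2610.18599}, 2026.

\bibitem{GG}
P. Gaspar and M. Guaraco.
\newblock The Weyl law for the phase transition spectrum and density of limit interfaces.
\newblock {\em Geom. Funct. Anal.}, 29:382--410, 2019.

\bibitem{Gro88}
M. Gromov.
\newblock Dimension, nonlinear spectra and width.
\newblock In {\em Geometric aspects of functional analysis}, Lecture Notes in Math. 1317, pages 132--184. Springer, 1988.

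\bibitem{Gro03}
M. Gromov.
\newblock Isoperimetry of waists and concentration of maps.
\newblock {\em Geom. Funct. Anal.}, 13:178--215, 2003.

\bibitem{GLWZ}
Q. Guang, M. Li, Z. Wang, and X. Zhou.
\newblock Min-max theory for free boundary minimal hypersurfaces II: general Morse index bounds and applications.
\newblock {\em arXiv:1907.12064}, 2019.

\bibitem{GWZ}
Q. Guang, Z. Wang, and X. Zhou.
\newblock Compactness and generic finiteness for free boundary minimal hypersurfaces (I).
\newblock {\em arXiv:1803.01509}, 2018.

\bibitem{Guth09}
L. Guth.
\newblock Minimax problems related to cup powers and Steenrod squares.
\newblock {\em Geom. Funct. Anal.}, 18:1917--1987, 2009.

\bibitem{GL}
L. Guth and Y. Liokumovich.
\newblock Parametric inequalities and Weyl law for the volume spectrum.
\newblock {\em arXiv:2202.11805}, 2022.

\bibitem{Hat}
A. Hatcher.
\newblock {\em Algebraic topology}.
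\newblock Cambridge University Press, 2002.

\bibitem{Hor}
L. H\"ormander.
\newblock The spectral function of an elliptic operator.
\newblock {\em Acta Math.}, 121:193--218, 1968.

\bibitem{Hut22}
M. Hutchings.
\newblock Elementary spectral invariants and quantitative closing lemmas for contact three-manifolds.
\newblock {\em arXiv:2208.01767}, 2022.

\bibitem{IMN}
K. Irie, F. C. Marques, and A. Neves.
\newblock Density of minimal hypersurfaces for generic metrics.
\newblock {\em Ann. of Math. (2)}, 187:963--972, 2018.

\bibitem{LZ}
M. Li and X. Zhou.
\newblock Min-max theory for free boundary minimal hypersurfaces I: regularity theory.
\newblock {\em arXiv:1611.02612}, 2016.

\bibitem{LMN}
Y. Liokumovich, F. C. Marques, and A. Neves.
\newblock Weyl law for the volume spectrum.
\newblock {\em Ann. of Math. (2)}, 187:933--961, 2018.

\bibitem{MNS}
F. C. Marques, A. Neves, and A. Song.
\newblock Equidistribution of minimal hypersurfaces for generic metrics.
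\newblock {\em Invent. Math.}, 216:421--443, 2019.

\bibitem{OSS}
P. Ozsv\'ath, A. Stipsicz, and Z. Szab\'o.
\newblock Concordance homomorphisms from knot Floer homology.
\newblock {\em Adv. Math.}, 315:366--426, 2017.

\bibitem{Sharp}
B. Sharp.
\newblock Compactness of minimal hypersurfaces with bounded index.
\newblock {\em J. Differential Geom.}, 106:317--339, 2017.

\bibitem{Ush}
M. Usher.
\newblock Hofer's metrics and boundary depth.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 46:57--128, 2013.

\bibitem{UZ}
M. Usher and J. Zhang.
\newblock Persistent homology and Floer--Novikov theory.
\newblock {\em Geom. Topol.}, 20:3333--3430, 2016.

\bibitem{Wang}
Z. Wang.
\newblock Existence of minimal hypersurfaces with non-empty free boundary for generic metrics.
\newblock {\em arXiv:1909.01787}, 2019.

\bibitem{Whi}
B. White.
\newblock The space of minimal submanifolds for varying Riemannian metrics.
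\newblock {\em Indiana Univ. Math. J.}, 40:161--200, 1991.

\bibitem{Yang}
C.-T. Yang.
\newblock On theorems of Borsuk--Ulam, Kakutani--Yamabe--Yujob\^o and Dyson, I.
\newblock {\em Ann. of Math. (2)}, 60:262--282, 1954.

\end{thebibliography}
\end{document}
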